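\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{latexsym,amsfonts,amsmath}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\dd}{\hbox{-}}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent\ignorespaces}

\title{A nearly single-exponential bound for colouring\\ graphs with no odd hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em hole} is an induced cycle with at least four vertices. Scott and Seymour showed that a graph with clique number $\omega$ and no hole of odd length can be coloured with $2^{2^{\omega+2}}$ colours. We reduce this to $2^{O(\omega\log^2\omega)}$, by splitting the vertex set into $\omega^{O(\log\omega)}$ parts none of which includes a maximum clique. We also prove that the fractional chromatic number of such a graph is at most $2^{\omega-1}$, the bound that a conjecture of Ho\`ang and McDiarmid predicts for its chromatic number.
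\end{abstract}

\section{Introduction}

Graphs are finite and simple, and $\log$ is the logarithm to base two. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$. A {\em hole} of $G$ is an induced cycle with at least four vertices, and an {\em antihole} is an induced subgraph whose complement is such a cycle. Either is called {\em odd} when its number of vertices is odd. Our starting point is the strong perfect graph theorem~\cite{CRST}:

\begin{thm}\label{spgt}
If $G$ has neither an odd hole nor an odd antihole, then $\chi(G)=\omega(G)$.
\end{thm}

Equality can fail once odd antiholes are permitted. Gy\'arf\'as~\cite{gyarfas} conjectured that $\chi$ is nevertheless bounded by a function of $\omega$, and Scott and Seymour~\cite{SS} confirmed this:

\begin{thm}\label{old}
Every graph $G$ with no odd hole satisfies $\chi(G)\le 2^{2^{\omega(G)+2}}$.
\end{thm}

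To our knowledge the doubly exponential order of this bound has not been improved; see~\cite{HSWY,HZC} for recent accounts. Our main result is the following.

\begin{thm}\label{main}
If $G$ has no odd hole and $\omega=\omega(G)\ge 1$, then $\chi(G)\le \omega^{\omega(\log\omega+8)}$.
\end{thm}

Thus $\chi(G)\le 2^{O(\omega\log^2\omega)}$. We obtain \ref{main} by iterating a partition theorem.

\begin{thm}\label{divide}
If $G$ has no odd hole and $\omega=\omega(G)\ge 2$, then $V(G)$ can be partitioned into at most $\omega^{\log\omega+8}$ sets, each inducing a subgraph with clique number less than $\omega$.
\end{thm}

Ho\`ang and McDiarmid~\cite{HM} conjectured that two sets suffice here, which would give $\chi(G)\le 2^{\omega-1}$. We have not proved their conjecture, nor any bound of the form $2^{O(\omega)}$; the exponent in \ref{main} is larger by a factor of order $\log^2\omega$. We can, however, prove the predicted bound for the fractional chromatic number $\chi_f$.

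\begin{thm}\label{frac}
Every graph $G$ with no odd hole satisfies $\chi_f(G)\le 2^{\omega(G)-1}$.
\end{thm}

\section{Background}

How large can $\chi$ be in a graph with no odd hole? It is at most four when $\omega=3$, by a theorem of Chudnovsky, Robertson, Seymour and Thomas~\cite{K4}. The lower bounds we know of are polynomial in $\omega$; for instance, an example in~\cite{SS} has $\chi$ about $\omega^{1.14}$ or more. Two conjectures predict upper bounds. One is the conjecture of Ho\`ang and McDiarmid just mentioned, and the other, due to Ho\`ang~\cite{hoang}, would give $\chi\le\binom{\omega+1}{2}$. Both have been verified when certain further induced subgraphs are excluded (see~\cite{CS,hoang,HM}). Even for graphs in which every hole has length four, the best bound we have found in the literature is $10^{20}2^{\omega^2}$, from~\cite[12.13]{survey}. For large $\omega$, \ref{main} improves that bound too.

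The proof of \ref{old} uses a breadth-first search, and colours each level with the help of a colouring of the previous one. For each colour class of the previous level, the set of its neighbours in the current level is coloured by induction on $\omega$. The inductive bound is therefore used twice, and is squared at every step. Our aim is to use it only once.

To do so, we split each level into a quasi-polynomial number of sets in which every clique has a common neighbour in the previous level. Section~\ref{sec:even} does this when all the relevant paths have even length, and it is the heart of the paper. Sections~\ref{sec:tame} and~\ref{sec:obtain} reduce the general case to that one, at the cost of a polynomial factor. Section~\ref{sec:frac} proves \ref{frac}.

Several ideas are borrowed. The use of cographs to record parities of paths comes from~\cite{SS}; we quote one theorem from that paper, and our \ref{tame} is a relative of its theorem 3.3. Excluding a four-vertex path by means of private neighbours, as in \ref{attached}, follows an argument credited there to Reed. The ``active'' vertices in the proof of \ref{even}, and the search for an edge with exactly one end attached to a large connected set, are adapted from section 2 of the paper of Chudnovsky, Scott, Seymour and Spirkl on long odd holes~\cite{long}. The recurrence in \ref{even} has the same shape as the one Scott, Seymour and Spirkl~\cite{P5} found for graphs with no induced five-vertex path. Finally, the proof of \ref{frac} is in the spirit of Reed and Seymour's fractional colouring of graphs with no large clique minor~\cite{RS}.

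\section{Using an even cover}\label{sec:even}

Let $A,B$ be disjoint sets of vertices of a graph $G$. We call $A$ {\em complete} to $B$ if all possible edges between them are present, and {\em anticomplete} to $B$ if none is. We say $A$ {\em covers} $B$ if each member of $B$ has a neighbour in $A$. The set of neighbours of $x$ in $A$ is written $N_A(x)$. A set $X$ is {\em connected} if the induced subgraph $G[X]$ is, and we abbreviate $\chi(G[X])$ and $\omega(G[X])$ to $\chi(X)$ and $\omega(X)$. We identify components with their vertex sets.

A {\em cograph} is a graph with no induced four-vertex path. The vertex set of a connected cograph with at least two vertices can be partitioned into two nonempty sets that are complete to each other, and consequently cographs satisfy $\chi=\omega$~\cite{seinsche}.

Suppose that $A$ covers $B$. We say $Y\subseteq B$ is {\em $A$-capped} if every nonempty clique included in $Y$ has a common neighbour in $A$. Such a set includes no maximum clique of $G$. For $Y\subseteq B$, let $\mu(A,Y)$ be the least number of $A$-capped sets with union $Y$. This is monotone and subadditive in $Y$, and $\mu(A,Y)\le\mu(A',Y)$ whenever $A'\subseteq A$ covers $Y$.

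An edge $xy$ of $G[B]$ is {\em $A$-crossing} if neither of $N_A(x),N_A(y)$ includes the other. Only these edges matter for $\mu$, in the following sense.

\begin{thm}\label{max}
Let $A$ cover $B$, and let $B_1,B_2$ be a partition of $B$ with no $A$-crossing edge between $B_1$ and $B_2$. Then $\mu(A,B)=\max(\mu(A,B_1),\mu(A,B_2))$. In particular, $\mu(A,B)$ is the maximum of $\mu(A,X)$ over the components $X$ of $G[B]$.
\end{thm}
\Proof
It is enough to show that if $Y_i\subseteq B_i$ is $A$-capped for $i=1,2$, then so is $Y_1\cup Y_2$. Let $C\subseteq Y_1\cup Y_2$ be a clique meeting both sets, and choose $a_i\in A$ complete to $C\cap Y_i$. If $a_1$ has a non-neighbour $y\in C\cap Y_2$ and $a_2$ has a non-neighbour $x\in C\cap Y_1$, then $xy$ is $A$-crossing, which is impossible. So one of $a_1,a_2$ is complete to $C$.\bbox

A {\em $B$-link} is an induced path of length at least two, with its ends outside $B$ and all its other vertices in $B$. If $B$ is connected, then any two nonadjacent vertices outside $B$ that have neighbours in $B$ are joined by a $B$-link. We call $(A,B)$ an {\em even cover} if $A$ covers $B$ and every $B$-link with both ends in $A$ has even length. In that case $(A',B')$ is also an even cover, whenever $A'\subseteq A$ covers $B'\subseteq B$.

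\begin{thm}\label{basic}
Let $(A,B)$ be an even cover. Then $N_A(x)\setminus N_A(y)$ is complete to $N_A(y)\setminus N_A(x)$, for every edge $xy$ of $G[B]$. Moreover, $\mu(A,B)\le\chi(A)$.
\end{thm}
\Proof
The first statement holds because there is no $B$-link of length three with ends in $A$. For the second, let $S\subseteq A$ be stable, and let $C\subseteq B$ be a nonempty clique covered by $S$. By the first statement, the sets $N_S(x)$ $(x\in C)$ form a chain under inclusion, and any member of the smallest is complete to $C$. So the vertices of $B$ with a neighbour in $S$ form an $A$-capped set. Now apply this to each class of a colouring of $G[A]$.\bbox

The next lemma allows us to discard the vertices whose neighbourhoods in $A$ are large.

\begin{thm}\label{light}
Let $w\ge 2$ be an integer, and let $(A,B)$ be an even cover with $\omega(A)\le w$. Call $x\in B$ {\em light} if $N_A(x)$ is the union of at most $w-1$ sets, each with clique number at most $w/2$. Then the set of vertices of $B$ that are not light is $A$-capped.
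\end{thm}
\Proof
Let $C\subseteq B$ be a minimal nonempty clique with no common neighbour in $A$. We must show that $C$ contains a light vertex. Certainly $|C|\ge 2$. For each $x\in C$ there exists $a_x\in A$ that is complete to $C\setminus\{x\}$, and hence nonadjacent to $x$. These vertices are distinct, and pairwise adjacent by \ref{basic}; so $|C|\le w$.

Again by \ref{basic}, for distinct $x,y\in C$, one of the sets $N_A(x)\setminus N_A(y)$ and $N_A(y)\setminus N_A(x)$ has clique number at most $w/2$. Every tournament has a directed Hamilton path, so we can write $C=\{x_1,\ldots,x_k\}$ in such a way that
$$\omega\bigl(N_A(x_i)\setminus N_A(x_{i+1})\bigr)\le w/2\qquad(1\le i<k).$$
Each member of $N_A(x_1)$ has a non-neighbour in $C$, and so belongs to one of these $k-1$ sets. Thus $x_1$ is light.\bbox

So far we have not excluded odd holes. We use their absence through the following three facts.

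\begin{thm}\label{p4}
Let $(A,B)$ be an even cover in a graph $G$ with no odd hole, and let $a\dd b\dd c\dd d$ be an induced path of $G[A]$. Then no connected subset of $B$ is anticomplete to $\{b,c\}$ and contains neighbours of both $a$ and $d$.
\end{thm}
\Proof
If $Z$ were such a set, there would be a $Z$-link between $a$ and $d$. It has even length, and so its union with $a\dd b\dd c\dd d$ is an odd hole.\bbox

\begin{thm}\label{attached}
Let $(A,B)$ be an even cover in a graph with no odd hole, let $A'\subseteq A$, and let $X\subseteq B$ be connected and anticomplete to $A'$. If $Y\subseteq B$ is covered both by $A'$ and by $X$, then $\mu(A',Y)\le\omega(A)$.
\end{thm}
\Proof
Choose $M\subseteq A'$ minimal covering $Y$, and suppose that $a\dd b\dd c\dd d$ is an induced path of $G[M]$. By minimality there exist $x,y\in Y$ with $N_M(x)=\{a\}$ and $N_M(y)=\{d\}$. But then the set $X\cup\{x,y\}$ contradicts \ref{p4}. So $G[M]$ is a cograph, and \ref{basic} gives $\mu(A',Y)\le\mu(M,Y)\le\chi(M)\le\omega(A)$.\bbox

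\begin{thm}\label{split}
Let $(A,B)$ be an even cover in a graph with no odd hole, let $A'\subseteq A$, and let $X\subseteq B$ be connected and anticomplete to $A'$. Let $xy$ be an $A'$-crossing edge of $G[B]$, such that $x$ has a neighbour in $X$ and $y$ does not. Then there are disjoint sets $P,Q\subseteq A$, complete to each other, such that $\omega(P),\omega(Q)<\omega(A)$ and $P\cup Q\cup N_A(x)\cup N_A(y)$ covers $X$.
\end{thm}
\Proof
Choose $a\in A'$ adjacent to $x$ and not to $y$, and $a'\in A'$ adjacent to $y$ and not to $x$. Then $x,y\notin X$, and $a,a'$ are adjacent by \ref{basic}. Let $W$ be the set of vertices of $A$ that have a neighbour in $X$ and are nonadjacent to both $x$ and $y$.

Let $b\in W$, and let $R$ be an $X$-link between $x$ and $b$. The two paths
$$a\dd x\dd R\dd b\qquad\text{and}\qquad a'\dd y\dd x\dd R\dd b$$
have length at least three, and neither has a chord except possibly an edge joining its ends. Such a path has even length if its ends are nonadjacent, since $(A,B)$ is an even cover. It has odd length if its ends are adjacent, since there is no odd hole. As the two lengths differ by one, $b$ is adjacent to exactly one of $a,a'$.

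Thus $P=N_W(a)$ and $Q=N_W(a')$ partition $W$, and both have clique number less than $\omega(A)$. If $b\in P$ and $b'\in Q$ were nonadjacent, then the induced path $b\dd a\dd a'\dd b'$ and the set $X$ would contradict \ref{p4}. So $P$ is complete to $Q$. Finally, each vertex of $X$ has a neighbour in $A$, and that neighbour lies in $W\cup N_A(x)\cup N_A(y)$.\bbox

For real $w\ge 1$, define $g(w)=w^{\log w+3}$. This function is increasing, and for $w\ge 2$ it satisfies
$$g(w/2)=\frac{g(w)}{4w^2}\qquad\text{and}\qquad g(w-1)\le (w-1)^{\log w+3}\le\Bigl(1-\frac1w\Bigr)g(w).$$
Hence $g(w-1)+4w\,g(w/2)\le g(w)$. Here is the main result of the section.

\begin{thm}\label{even}
Let $w\ge 1$ be an integer, and let $(A,B)$ be an even cover in a graph with no odd hole, with $\omega(A)\le w$. Then $\mu(A,B)\le g(w)$.
\end{thm}
\Proof
We use induction on $w$. The case $w=1$ follows from \ref{basic}, so let $w\ge 2$. Put
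$$h=g(w/2)\ge 1\qquad\text{and}\qquad\theta=g(w-1)+(2w-1)h.$$
Call $X\subseteq B$ {\em heavy} if it is connected and $\mu(A,X)>\theta$.

Write $A=\{a_1,\ldots,a_n\}$, and let $A_j=\{a_1,\ldots,a_j\}$ for $0\le j\le n$. The {\em index} of $x\in B$ is the least $j$ such that $x$ is adjacent to $a_j$. A vertex with index $j$ is {\em active} if it has a neighbour in some heavy set that is anticomplete to $A_j$. Define ``light'' as in \ref{light}. Let $T$ be the set of light vertices that are active, and $U$ the set of light vertices that are not.

\claim{1}{$\mu(A,U)\le\theta+1$.}
Let $Z$ be a component of $G[U]$, let $j$ be the least index of a vertex in $Z$, and let $N=N_Z(a_j)$. Every vertex of $N$ has index $j$, and $N$ is $A$-capped. Each component $X$ of $G[Z\setminus N]$ is anticomplete to $A_j$, and contains a neighbour of some vertex of $N$. That vertex is not active, so $\mu(A,X)\le\theta$. Two applications of \ref{max} now give (1).

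\claim{2}{$\mu(A,T)\le w$.}
Suppose otherwise. Choose $j$ minimum such that $A_j$ covers some $Y\subseteq T$ with $\mu(A_j,Y)>w$, and for this $j$ choose $Y$ minimal. If $A_{j-1}$ covered $Y$, we would have $\mu(A_{j-1},Y)\ge\mu(A_j,Y)>w$, against the choice of $j$. So some $z\in Y$ has index $j$. Since $z$ is active, it has a neighbour in a heavy set $X$ that is anticomplete to $A_j$. Note that $X\cap Y=\emptyset$, because $A_j$ covers $Y$.

Let $Y'$ be the set of vertices of $Y$ with a neighbour in $X$. Then $z\in Y'$, and $Y'\ne Y$ by \ref{attached}. By \ref{max} and the minimality of $Y$, there is an $A_j$-crossing edge $xy$ with $x\in Y'$ and $y\in Y\setminus Y'$. Let $P,Q$ be as in \ref{split}, applied with $A'=A_j$. Since $\omega(P)+\omega(Q)\le w$, we may assume that $\omega(Q)\le w/2$; and $\omega(P)\le w-1$.

Both $x$ and $y$ are light. So $X$ is covered by the union of $P$ and at most $2w-1$ further subsets of $A$, each with clique number at most $\lfloor w/2\rfloor$. Apply the inductive hypothesis to each of these subsets, paired with the set of its neighbours in $X$. We obtain
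$$\mu(A,X)\le g(w-1)+(2w-1)h=\theta,$$
although $X$ is heavy. This contradiction establishes (2).

\medskip
By \ref{light}, the set $B\setminus(T\cup U)$ is $A$-capped. Together with (1) and (2), this shows that
$$\mu(A,B)\le\theta+w+2\le g(w-1)+4wh\le g(w),$$
as required.\bbox

\section{Allowing odd links}\label{sec:tame}

Consecutive levels of a breadth-first search need not form an even cover, so we need a wider notion. Let $A$ cover $B$. We call $(A,B)$ {\em tame} if there is a cograph $H$, whose vertices are the components of $G[A]$, with the following property: a $B$-link with ends $a,b\in A$ has odd length if and only if the components containing $a$ and $b$ are distinct and adjacent in $H$.

For a component $K$ of $G[A]$, let $B_K$ be the set of vertices of $B$ with a neighbour in $K$. If $(A,B)$ is tame, then each $(K,B_K)$ is an even cover.

\begin{thm}\label{tame}
Let $(A,B)$ be tame in a graph $G$, and let $n\ge 1$ be an integer such that $\mu(K,B_K)\le n$ for every component $K$ of $G[A]$. Then $\mu(A,B)\le n\,\omega(G)$.
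\end{thm}
\Proof
Let $H$ be as in the definition. For $x\in B$, let $\psi(x)$ be the set of components of $G[A]$ that contain a neighbour of $x$. It is nonempty, and by considering links of length two we see that it is stable in $H$.

Let $F$ be the graph with vertex set $B$ whose edges are the edges $xy$ of $G[B]$ with $\psi(x)\cap\psi(y)=\emptyset$. For each such edge, by considering links of length three we see that $\psi(x)$ is complete to $\psi(y)$ in $H$.

\claim{1}{$\chi(F[Y])=\omega(F[Y])$ for every $Y\subseteq B$.}
We use induction on $|Y|$, and may assume that $F[Y]$ is connected and $|Y|\ge 2$. Then the union of the sets $\psi(y)$ $(y\in Y)$ induces a connected subgraph of $H$ with at least two vertices. So this union can be partitioned into nonempty sets $H_1,H_2$ that are complete to each other in $H$. Each $\psi(y)$, being stable, is a subset of one of them. Thus the sets $Y_i=\{y\in Y:\psi(y)\subseteq H_i\}$ $(i=1,2)$ are nonempty and partition $Y$, and all edges of $G$ between them belong to $F$.

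Suppose that $xy$ is an edge of $F[Y_1]$, and $z\in Y_2$ is adjacent to $y$ and not to $x$. Choose $a\in N_A(x)$ and $b\in N_A(z)$. Then $a\dd x\dd y\dd z\dd b$ is a $B$-link of even length between two components that are adjacent in $H$, which is impossible. Hence each vertex of $Y_2$ is complete or anticomplete to each component of $F[Y_1]$, and the same holds with $Y_1,Y_2$ exchanged.

Let $c=\omega(F[Y])$, and let $P,Q$ be components of $F[Y_1],F[Y_2]$ respectively. If there is an edge between $P$ and $Q$, then they are complete to each other in $F$, and so $\omega(F[P])+\omega(F[Q])\le c$. By induction, we may colour each $F[P]$ with the first $\omega(F[P])$ members of $\{1,\ldots,c\}$, and each $F[Q]$ with the last $\omega(F[Q])$. This is a $c$-colouring of $F[Y]$, and (1) follows.

\claim{2}{Let $C$ be a minimal nonempty clique of $G[B]$ with no common neighbour in $A$. If $C$ is stable in $F$, then there is a component $K$ of $G[A]$ such that $\psi(x)=\{K\}$ for all $x\in C$.}
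We have $|C|\ge 2$. Let $x\in C$, choose $a\in A$ complete to $C\setminus\{x\}$, and let $K$ be the component containing $a$. Every $b\in N_A(x)\setminus K$ has a non-neighbour $y\in C$, and then $b\dd x\dd y\dd a$ is a $B$-link of odd length. So every member of $\psi(x)\setminus\{K\}$ is adjacent to $K$ in $H$.

Now take any $y\in C\setminus\{x\}$. The set $\psi(y)$ is stable in $H$ and contains $K$, and it meets $\psi(x)$ because $xy\notin E(F)$. It follows that $K\in\psi(x)$; and then $\psi(x)=\{K\}$, since $\psi(x)$ is stable. Thus all the sets $\psi(x)$ $(x\in C)$ are singletons. They pairwise intersect, so they are equal, and (2) holds.

\medskip
By (1), $B$ is the union of $\omega(G)$ stable sets of $F$, so it suffices to show that $\mu(A,Y)\le n$ for each stable set $Y$ of $F$. For each component $K$, partition $\{y\in Y:\psi(y)=\{K\}\}$ into $K$-capped sets $Y_K^1,\ldots,Y_K^n$, some possibly empty. Let $Y^i=\bigcup_K Y^i_K$, and add the remaining vertices of $Y$ to $Y^1$. By (2), a minimal nonempty clique in $Y^i$ with no common neighbour in $A$ would lie in a single $Y_K^i$, which is impossible. So each $Y^i$ is $A$-capped.\bbox

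\section{Obtaining tame covers}\label{sec:obtain}

Following~\cite{SS}, a {\em levelling} is a sequence $(L_0,\ldots,L_k)$ of disjoint sets of vertices with $|L_0|=1$, such that $L_{i-1}$ covers $L_i$ for $1\le i\le k$, and $L_h$ is anticomplete to $L_i$ whenever $h\le i-2$. We need the following result of Scott and Seymour~\cite[4.1]{SS}.

\begin{thm}\label{quoted}
Let $(L_0,\ldots,L_k)$ be a levelling in a graph, with $L_k$ stable, and put $L=L_0\cup\cdots\cup L_{k-1}$. Assume that
\begin{itemize}
\item any two $L$-links with the same pair of ends in $L_k$ have lengths of equal parity; and
\item for $1\le i<k$, adjacent vertices of $L_i$ have the same neighbours in $L_{i-1}$.
\end{itemize}
Then the pairs of vertices of $L_k$ that are joined by an odd $L$-link are the edges of a cograph on $L_k$.
\end{thm}

Much of the work in~\cite{SS} goes into arranging the second hypothesis. We avoid that work by passing to a minimal connected subgraph, where the hypothesis holds automatically. Call two vertices of a graph {\em consistent} if all induced paths between them have lengths of the same parity.

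\begin{thm}\label{terminals}
Let $J$ be a connected graph, and let $D\subseteq V(J)$ be a set of pairwise consistent vertices. Let $H$ be the graph on $D$ in which two vertices are adjacent when the induced paths of $J$ between them are odd. Then $D$ can be partitioned into two sets, possibly empty, each inducing a cograph in $H$.
\end{thm}
\Proof
We may assume that $D\ne\emptyset$, and that no proper connected induced subgraph of $J$ includes $D$. Thus every vertex $u\notin D$ is a cutvertex of $J$, and every component of $J\setminus u$ meets $D$.

\claim{1}{Every two vertices of $J$ are consistent.}
All paths between two given vertices pass through the same sequence of blocks. So if (1) fails, there are a block $Z$ and vertices $u,v$ of $Z$ that are joined in $Z$ by induced paths of both parities. If $u\in D$, let $P_u$ be the one-vertex path $u$. Otherwise, let $P_u$ be an induced path from $u$ to $D$ whose other vertices lie in a component of $J\setminus u$ disjoint from $Z$. Define $P_v$ in the same way. Adding $P_u$ and $P_v$ to the two paths gives induced paths of both parities between two members of $D$. This is impossible, so (1) holds.

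\medskip
Fix $r\in V(J)$, and split $D$ into two sets according to the parity of the distance from $r$. Let $D'$ be one of them, and assume it is nonempty. Fix $k>|V(J)|$. For each $u\in D'$, attach at $u$ a new pendant path, whose other end $u^*$ is at distance $k$ from $r$. Call the resulting graph $J^*$. The new paths all have lengths of the same parity, and every two vertices of $J^*$ are consistent.

Let $L_i$ be the set of vertices at distance $i$ from $r$ in $J^*$. Then $(L_0,\ldots,L_k)$ is a levelling, and $L_k=\{u^*:u\in D'\}$ is stable. Suppose that $u,v\in L_i$ are adjacent, and $t\in L_{i-1}$ is adjacent to $v$ and not to $u$. A shortest path from $r$ to $t$, followed by $v$ and $u$, is an induced path of length $i+1$. But there is also an induced path of length $i$ from $r$ to $u$, a contradiction. Hence \ref{quoted} applies, and the cograph that it provides is isomorphic to $H[D']$.\bbox

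\begin{thm}\label{level}
Let $G$ have no odd hole, let $\omega=\omega(G)$, and let $(L_0,\ldots,L_k)$ be a levelling in $G$ with $k\ge 2$. Then $\mu(L_{k-1},L_k)\le 2\omega^3g(\omega)$.
\end{thm}
\Proof
By \ref{max} it suffices to bound $\mu(A,B)$, where $B$ is a component of $G[L_k]$ and $A$ is the set of vertices of $L_{k-1}$ with a neighbour in $B$. Choose $S\subseteq L_{k-2}$ minimal covering $A$. For each $s\in S$, choose $d(s)\in A$ whose only neighbour in $S$ is $s$.

\claim{1}{Let $s,t\in S$ be distinct and nonadjacent. There is an $(A\cup B)$-link between $s$ and $t$. All such links, and all induced paths of $G[S]$ between $s$ and $t$, have lengths of the same parity.}
Since $|S|\ge 2$, we have $k\ge 3$. So there is an $(L_0\cup\cdots\cup L_{k-3})$-link between $s$ and $t$. It forms a hole with each $(A\cup B)$-link between them, and hence the latter links all have the same parity. Moreover, the set $B\cup\{d(s),d(t)\}$ is connected and anticomplete to $S\setminus\{s,t\}$. A link between $s$ and $t$ through this set therefore exists, and forms a hole with each induced path of $G[S]$ between $s$ and $t$. This gives (1).

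\medskip
Write $\pi(s,t)\in\{0,1\}$ for the parity in (1), and put $\pi(s,s)=0$.

\claim{2}{$S$ is the union of $2\omega$ stable sets $S'$, on each of which the pairs $s,t$ with $\pi(s,t)=1$ are the edges of a cograph.}
Suppose that $G[S]$ has an antihole with $m\ge 6$ vertices $v_1,\ldots,v_m$, numbered in order along the complementary cycle. Then $v_2\dd v_5\dd v_3$ and $v_2\dd v_4\dd v_1\dd v_3$ are induced paths, contrary to (1). An antihole with five vertices is an odd hole. So by \ref{spgt}, $S$ is the union of $\omega$ stable sets.

Let $S_0$ be one of them, let $D=\{d(s):s\in S_0\}$, and let $J=G[D\cup B]$, which is connected. Each $s\in S_0$ has exactly one neighbour in $J$, namely $d(s)$. Thus every induced path of $J$ between $d(s)$ and $d(t)$ extends to an $(A\cup B)$-link between $s$ and $t$, and so has parity $\pi(s,t)$. Applying \ref{terminals} to each $S_0$ in this way yields (2).

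\medskip
Let $S'$ be one of the sets in (2), and let $A'$ be the set of vertices of $A$ with a neighbour in $S'$. Then $(S',A')$ is tame. The components of $G[S']$ are single vertices, so \ref{tame}, with $n=1$, shows that $A'$ is the union of $\omega$ sets that are $S'$-capped. Consequently $A$ is the union of $2\omega^2$ sets, each of which is $S'$-capped for one of the sets $S'$.

Fix one of them, say $M$, and the corresponding set $S'$. By a {\em parent} of a vertex of $M$ we mean one of its neighbours in $S'$. Every vertex of $M$ has a parent, and adjacent vertices of $M$ have a common parent. Since $B$ is connected, any two nonadjacent vertices of $M$ are joined by a $B$-link.

\claim{3}{Let $R$ be a $B$-link with ends $a,b\in M$, and let $s,t$ be parents of $a,b$ respectively. Then $R$ has parity $\pi(s,t)$.}
If $s$ is nonadjacent to $b$ and $t$ is nonadjacent to $a$, then $s\dd a\dd R\dd b\dd t$ is an $(A\cup B)$-link, and the claim follows. So by symmetry we may assume that $s$ is adjacent to $b$. Then adding $s$ to $R$ gives a hole, and so $R$ is even. Also, either $s=t$ or $s\dd b\dd t$ is an $(A\cup B)$-link, and so $\pi(s,t)=0$. Hence (3) holds.

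\medskip
For distinct nonadjacent $a,b\in M$, we may therefore write $\pi(a,b)$ for the common parity of the $B$-links between them. Let $B'$ be the set of vertices of $B$ with a neighbour in $M$.

\claim{4}{$(M,B')$ is tame.}
If $a,a'\in M$ are adjacent, and $b\in M$ is nonadjacent to both, then $\pi(a,b)=\pi(a',b)$ by (3), since $a,a'$ have a common parent. We use this twice.

First, let $a,b$ be distinct nonadjacent vertices in the same component of $G[M]$, and let $a=a_0,a_1,\ldots,a_m=b$ be a shortest path of $G[M]$ between them. Then $\pi(a,b)=\pi(a_{m-2},b)$. Let $s$ be a common parent of $a_{m-2},a_{m-1}$, and let $t$ be a common parent of $a_{m-1},b$. Both are adjacent to $a_{m-1}$, so $\pi(s,t)=0$. By (3), $\pi(a,b)=0$.

Second, if $K,K'$ are distinct components of $G[M]$, then $\pi(a,b)$ takes the same value for all $a\in K$ and $b\in K'$. For each component $K$, choose a parent $s_K$ of one of its vertices. By (3), that value is $\pi(s_K,s_{K'})$. Let $H$ be the graph on the components in which $K,K'$ are adjacent when this value is $1$. If $s_K=s_{K'}$, then $K,K'$ have the same neighbours in $H$. So an induced four-vertex path of $H$ would give four distinct vertices $s_K$ inducing a path in the cograph of (2). Thus $H$ is a cograph, and (4) follows.

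\medskip
For each component $K$ of $G[M]$, the pair $(K,B'_K)$ is an even cover, and so $\mu(K,B'_K)\le\lfloor g(\omega)\rfloor$ by \ref{even}. From (4) and \ref{tame} we obtain $\mu(A,B')\le\mu(M,B')\le\omega g(\omega)$. There are $2\omega^2$ sets $M$, and the corresponding sets $B'$ have union $B$. Hence $\mu(A,B)\le 2\omega^3g(\omega)$.\bbox

We can now deduce the first two results of the introduction.

\medskip
\noindent{\bf Proof of \ref{divide}.}\ \
Choose one vertex from each component of $G$, and let $L_k$ be the set of vertices at distance $k$ from the chosen vertex of their component. Neither $L_0$ nor $L_1$ includes a clique of size $\omega$. By \ref{level}, applied within each component, every other $L_k$ can be partitioned into at most $2\omega^3g(\omega)$ sets that include no clique of size $\omega$. Distinct levels of the same parity are anticomplete, so we may merge their partitions. The total number of sets is at most
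$$4\omega^3g(\omega)=4\omega^{\log\omega+6}\le\omega^{\log\omega+8},$$
since $\omega\ge 2$.\bbox

\noindent{\bf Proof of \ref{main}.}\ \
Graphs with clique number one are $1$-colourable. So \ref{divide} and induction on $\omega$ give
$$\chi(G)\le\prod_{j=2}^{\omega}j^{\log j+8}\le\omega^{\omega(\log\omega+8)},$$
which is the bound claimed.\bbox

\section{Fractional colouring}\label{sec:frac}

For fractional colouring we need only find one large stable set, and so we can afford to keep just a stable subset of each level of the search. The covers that arise are then even and stable. By linear programming duality, the following statement implies \ref{frac}. For a function $f$ on $V(G)$ and $X\subseteq V(G)$, we write $f(X)=\sum_{v\in X}f(v)$.

\begin{thm}\label{weights}
Let $w\ge 1$ be an integer, let $G$ be a graph with no odd hole and with $\omega(G)\le w$, and let $f$ be a nonnegative real function on $V(G)$. Then $G$ has a stable set $I$ with $f(I)\ge 2^{1-w}f(V(G))$.
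\end{thm}
\Proof
We use induction on $w$, and for fixed $w$ on $|V(G)|$. We may assume that $w\ge 2$ and that $G$ has a vertex $v$. Put $L_0=S_0=\{v\}$. Suppose that we have defined disjoint sets $L_0,\ldots,L_i$, and stable sets $S_j\subseteq L_j$ for $0\le j\le i$. Let $L_{i+1}$ be the set of vertices outside $L_0\cup\cdots\cup L_i$ that have a neighbour in $S_i$.

By construction, $(S_0,\ldots,S_i,L_{i+1})$ is a levelling. Any two vertices of $S_i$ are joined by an $(S_0\cup\cdots\cup S_{i-1})$-link, and this link is even because all the sets $S_j$ are stable. It forms a hole with any $L_{i+1}$-link between the same two vertices. Hence $(S_i,L_{i+1})$ is an even cover. By \ref{basic}, $L_{i+1}$ is $S_i$-capped, and so $\omega(L_{i+1})\le w-1$. By induction we may choose a stable set $S_{i+1}\subseteq L_{i+1}$ with $f(S_{i+1})\ge 2^{2-w}f(L_{i+1})$.

Stop when $L_{i+1}$ is empty, and let $L$ be the union of the sets $L_j$. The two sets $S_0\cup S_2\cup\cdots$ and $S_1\cup S_3\cup\cdots$ are stable, and their total weight is at least $2^{2-w}f(L)$. So one of them, say $I_1$, satisfies $f(I_1)\ge 2^{1-w}f(L)$. All neighbours of vertices of $I_1$ lie in $L$. Thus we may take $I$ to be the union of $I_1$ and the stable set that induction provides in $G\setminus L$.\bbox

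Repeatedly removing the stable set given by \ref{weights}, with all weights equal, shows that an $n$-vertex graph with no odd hole has $\chi\le 2^{\omega-1}\ln n+1$. So a sequence of such graphs with $\chi$ superexponential in $\omega$ would need $\ln n$ to be superexponential in $\omega$ as well.

The only superpolynomial loss in the proof of \ref{divide} comes from \ref{even}. We know of no even cover, in a graph with no odd hole, for which $\mu(A,B)>\omega(A)$. Any polynomial bound in \ref{even} would improve \ref{main} to $\omega^{O(\omega)}$. A constant bound there is impossible, however: if $A$ and $B$ are cliques of size $w$ joined by a perfect matching, then $\mu(A,B)=w$. Reaching $2^{O(\omega)}$ therefore appears to require a further idea.

\end{document}
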